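\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\avg}{avg}

\title{\bf The Singular Set of Minimizers of Discontinuous Quasiconvex Integrals with General Growth:\\ a Dimension Bound and its Sharpness}
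\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quasiconvex integrals $\int_\Omega f(x,u,Du)\dd x$ with Orlicz growth, possibly degenerate, which are VMO in $x$ and continuous in $u$. Their minimizers are shown to be H\"older continuous, with every exponent, outside a closed set of Hausdorff dimension at most $n-\delta$. Here $\delta>0$ does not depend on the moduli of the coefficients. No bound below $n$ holds for the whole class: for every $n\ge2$ and $d\in(n-2,n)$ we construct a smooth, strongly polyconvex integrand on $\R^{66\times n}$ and a minimizer whose singular set has dimension $d$.
\end{abstract}

\section{Introduction}

This paper concerns the size of the singular set of minimizers of
\begin{equation}\label{functional}
\mathcal F(u):=\int_\Omega f(x,u,Du)\dd x ,
\end{equation}
where $\Omega\subset\R^n$ is open and bounded, $u:\Omega\to\R^N$ and $n,N\ge2$. The integrand is quasiconvex, grows like an $N$-function $\varphi$, and is only VMO in $x$ and continuous in $u$. Goodrich, Scilla and Stroffolini \cite{GSS} proved that minimizers are of class $C^{0,\alpha}$, for all $\alpha<1$, outside a relatively closed Lebesgue null set.

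Under the same hypotheses, Theorem~\ref{thm1} shows that this set has Hausdorff dimension at most $n-\delta$. Theorem~\ref{thm2} shows that $\delta$ can be arbitrarily small, even for smooth, autonomous, polyconvex integrands of quadratic growth. In particular, the bound $n-2$ of the convex theory fails for quasiconvex integrals.

\subsection{Literature review}

Partial regularity under quasiconvexity goes back to Evans \cite{Ev}. Partial H\"older continuity was obtained by Foss and Mingione \cite{FM} for continuous coefficients, and in \cite{BDHS,Bo} for VMO coefficients. Orlicz growth was treated in \cite{DLSV,CO}, and \cite{GSS} combined it with the VMO condition. See \cite{OSS} for the boundary and \cite{JO} for double phase growth. The interior results among these give a singular set of measure zero.

Kristensen and Mingione \cite{KM} showed that the singular set of a Lipschitz minimizer is uniformly porous, and so has dimension less than $n$. De Filippis, Kristensen, Mingione and Strong \cite{DKMS} recently removed the Lipschitz assumption. They treat non-degenerate integrands with $p$-growth, $p\ge2$, that are H\"older continuous in $(x,u)$, and prove that $Du$ is fractionally differentiable. Their bound tends to $n$ as the H\"older exponent of the coefficients tends to zero. It concerns the set where $Du$ is not H\"older continuous. With our coefficients one can only ask for H\"older continuity of $u$, so Theorem~\ref{thm1} complements their result and does not contain it.

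Smooth uniformly convex integrands can have singular minimizers \cite{SY,MS}, but the singular set then has dimension at most $n-2$. For polyconvex integrands there are nowhere $C^1$ critical points \cite{Sz}. Minimizers are more rigid. Guerra and Tione \cite{GT} have recently constructed the first singular one in the plane, a Lipschitz map $\R^2\to\R^6$ with one singular point. This gives dimension $n-2$ in $\R^n$. They also recall the long-standing problem of improving the bound of \cite{KM} or showing that this cannot be done. Theorem~\ref{thm2} shows that no bound depending only on $n$ and $N$ improves on \cite{KM} or \cite{DKMS} when $N\ge66$.

\subsection{Strategy of the proof}

As in \cite{KM,DKMS}, the dimension bound comes from the Caccioppoli inequality of the second kind, which prevents the excess from being large at all scales on a large set. Those papers use Dorronsoro's theorem. We measure the excess by the defect in Jensen's inequality for $\varphi(|Du|)$. This defect splits exactly when a cube is subdivided, for any $\varphi$, and filling the hole then gives geometric decay of its integral.

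The errors caused by the coefficients have no rate and cannot be summed over all scales. We therefore iterate only a fixed number of times, on a neighbourhood of the singular set. There the excess controls the full energy, so the estimate can be restarted.

For the examples we follow \cite{GT} in making the integrand vanish on a set containing the range of the gradient. The use of quadratic null Lagrangians in such constructions goes back to \v Sver\'ak and Yan \cite{SY}. Our map is self-similar with respect to a planar Cantor set. Its gradient lies in a cone $K$, which is not a manifold. The components of the map are designed so that a sum of minors of matrices in $K$ is never the minor vector of one matrix, except trivially. This allows us to separate $K$ from every other matrix by a polyconvex quadratic form.

\subsection{Assumptions and statement of the main results}

The hypotheses are those of \cite{GSS}. The $N$-function $\varphi$ satisfies, for some $1<\mu_1\le\mu_2$, $c_0>0$ and $\beta_0\in(0,1)$:
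\begin{itemize}
\item[($\varphi$1)] $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$;
\item[($\varphi$2)] $\mu_1-1\le t\varphi''(t)/\varphi'(t)\le\mu_2-1$ for $t>0$;
\item[($\varphi$3)] $|\varphi''(t+s)-\varphi''(t)|\le c_0\varphi''(t)(|s|/t)^{\beta_0}$ for $|s|<t/2$.
\end{itemize}
The integrand $f=f(x,u,P)$ is Borel. As a function of $P$ it is $C^1$, and $C^2$ away from $P=0$. Uniformly in $(x,u)$, with $\nu,L>0$:
\begin{itemize}
\item[(F1)] $f(x,u,P)-f(x,u,0)\ge\nu\varphi(|P|)$;
\item[(F2)] $|Df(x,u,P)|\le L\varphi'(|P|)$ and $|D^2f(x,u,P)|\le L\varphi''(|P|)$ for $P\neq0$;
\item[(F3)] for all balls $B\subset\Omega$ and $\eta\in C_c^\infty(B,\R^N)$,
\[
\int_B f(x,u,P+D\eta(y))-f(x,u,P)\dd y\ge\nu\int_B\varphi''(|P|+|D\eta|)|D\eta|^2\dd y;
\]
\item[(F4)] $|f(x,u,P)-(f(\cdot,u,P))_{x_0,r}|\le v_{x_0}(x,r)\varphi(|P|)$ for $x\in B_r(x_0)$ and $r\le1$, where $0\le v_{x_0}\le2L$ and
\[
\cV(\varrho):=\sup_{x_0}\sup_{r\le\varrho}\fint_{B_r(x_0)}v_{x_0}(x,r)\dd x\to0\quad\text{as }\varrho\to0;
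\]
\item[(F5)] $|f(x,u,P)-f(x,u_0,P)|\le L\omega(|u-u_0|)\varphi(|P|)$, with a concave modulus of continuity $\omega\le1$;
\item[(F6)] $|D^2f(x,u,Q+P)-D^2f(x,u,Q)|\le c_0\varphi''(|Q|)(|P|/|Q|)^{\beta_0}$ for $0<|P|\le|Q|/2$;
\item[(F7)] $Df(x,u,tP)/\varphi'(t)\to P$ as $t\downarrow0$, uniformly for $|P|=1$.
\end{itemize}
In (F6) we have corrected a misprint in the base point. We write (F3) with the parameter $\mu$ of \cite{GSS} equal to zero, as it is used there.

A minimizer is a map $u\in W^{1,\varphi}(\Omega,\R^N)$ that minimizes $\mathcal F$ in $u+W^{1,\varphi}_0(\Omega,\R^N)$. With the shifted functions $\varphi_a$ of Section~\ref{sec:N}, put
\begin{gather*}
E(x,\varrho):=\fint_{B_\varrho(x)}\varphi(|Du|)\dd y,\qquad \Theta(x,\varrho):=\varrho\,\varphi^{-1}(E(x,\varrho)),\\
\Phi(x,\varrho):=\fint_{B_\varrho(x)}\varphi_{|(Du)_{x,\varrho}|}\big(|Du-(Du)_{x,\varrho}|\big)\dd y .
\end{gather*}

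\begin{theorem}\label{thm1}
Assume {\rm($\varphi$1)--($\varphi$3)} and {\rm(F1)--(F7)}, and let $u$ be a minimizer of \eqref{functional}. There are $\delta=\delta(n,N,\mu_1,\mu_2,\nu,L)\in(0,1]$ and an open set $\Omega_0\subset\Omega$ such that
\[
u\in C^{0,\alpha}_{\rm loc}(\Omega_0,\R^N)\ \text{ for every }\alpha\in(0,1),\qquad \dim_{\mathcal H}(\Omega\setminus\Omega_0)\le n-\delta .
\]
Moreover $\Omega\setminus\Omega_0\subset\Sigma_1\cup\Sigma_2$, where
\[
\Sigma_1:=\Big\{x\in\Omega:\liminf_{\varrho\to0}\frac{\Phi(x,\varrho)}{1+E(x,\varrho)}>0\Big\},\qquad
\Sigma_2:=\Big\{x\in\Omega:\limsup_{\varrho\to0}\Theta(x,\varrho)>0\Big\}.
\]
\end{theorem}

An integrand $f$ is \emph{strongly polyconvex} if $f-\eps|\cdot|^2$ is polyconvex for some $\eps>0$.

\begin{theorem}\label{thm2}
Let $n\ge2$, $N\ge66$, $n-2<d<n$ and $\frac{d-n+2}{2}<\alpha_0\le1$. There is a strongly polyconvex $f\in C^\infty(\R^{N\times n})$ which satisfies {\rm(F1)--(F7)} with $\varphi(t)=t^2$, and
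\begin{equation}\label{symbol}
|D^kf(P)|\le C_k(1+|P|)^{2-k}\qquad\text{for all }k\ge0,
\end{equation}
and has the following property. On a cube $\Omega$, the functional $\int_\Omega f(Du)\dd x$ has a minimizer $u$ which is smooth outside a relatively closed set $\Sigma$ with $\dim_{\mathcal H}\Sigma=d$, and:
\begin{itemize}
\item[\rm(i)] if $\alpha_0<1$ and $\alpha>\alpha_0$, then $u$ is not $C^{0,\alpha}$ in any neighbourhood of any point of $\Sigma$;
\item[\rm(ii)] if $\alpha_0=1$, then $u$ is Lipschitz, and is not $C^1$ in any neighbourhood of any point of $\Sigma$.
\end{itemize}
\end{theorem}

By (i), the number $\delta$ in Theorem~\ref{thm1} cannot be independent of $\nu$ and $L$, even for fixed $n$, $N=66$ and $\varphi(t)=t^2$. By (ii), the same is true in \cite{KM,DKMS}. We have not optimized the number $66$. We do not decide whether a better bound holds for small $N$, and we do not determine the best $\delta$ in terms of $L/\nu$.

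\section{Preliminaries and basic results}

In Sections 2 and 3, $u$ is a minimizer as in Theorem~\ref{thm1}. Unless stated otherwise, constants $c$ and those implicit in $\sim$ depend only on $n,N,\mu_1,\mu_2,\nu,L$. Mean values are written $(w)_D$, or $(w)_{x,\varrho}$ if $D=B_\varrho(x)$. We set $Q(x,r):=x+(-r,r)^n$.

\subsection{Some basic facts on $N$-functions}\label{sec:N}

By ($\varphi$2), $\varphi(st)$ lies between $s^{\mu_1}\varphi(t)$ and $s^{\mu_2}\varphi(t)$. The shifted functions
\[
\varphi_a(t):=\int_0^t\varphi'(a+s)\frac{s}{a+s}\dd s,\qquad a\ge0,
\]
are convex and satisfy the $\Delta_2$-condition uniformly in $a$. With $\mathcal S(P):=\varphi'(|P|)P/|P|$ one has (see \cite{DE})
\begin{gather}
\varphi_a(t)\sim\frac{\varphi(a+t)}{(a+t)^2}\,t^2,\qquad\varphi(a+t)\sim\varphi_a(t)+\varphi(a),\label{shift}\\
\langle\mathcal S(P)-\mathcal S(A),P-A\rangle\sim\varphi_{|A|}(|P-A|).\label{monot}
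\end{gather}
Writing $a(x,\varrho):=|(Du)_{x,\varrho}|$, it follows that
\begin{equation}\label{basic}
\varphi(a)\le E\le c\,(\Phi+\varphi(a)),\qquad \varrho\,a\le\Theta .
\end{equation}
Integrating \eqref{monot} along the segment from $A$ to $P$ gives
\begin{equation}\label{breg}
\cB(P,A):=\varphi(|P|)-\varphi(|A|)-\langle\mathcal S(A),P-A\rangle\sim\varphi_{|A|}(|P-A|).
\end{equation}
For a ball or cube $D\subset\Omega$ define the \emph{Jensen defect}
\[
J(D):=\fint_D\varphi(|Du|)\dd y-\varphi(|(Du)_D|).
\]
For every matrix $A$,
\begin{equation}\label{pyth}
\fint_D\cB(Du,A)\dd y=J(D)+\cB((Du)_D,A).
\end{equation}
Consequently
\begin{equation}\label{Jmon}
J(B_\varrho(x))\sim\Phi(x,\varrho),\qquad |D'|\,J(D')\le|D|\,J(D)\quad\text{if }D'\subset D .
\end{equation}

\subsection{Some useful lemmas}

We use the following three estimates from \cite{GSS}. They are Lemmas 3.4, 3.11 and 3.14 of the arXiv version; see also \cite{Bo,CO}. All balls are contained in $\Omega$ and have radius at most a fixed $\varrho_0\in(0,1]$.

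\begin{proposition}[\cite{GSS}]\label{quoted}
There are exponents $\gamma,\beta\in(0,1)$ for which the following hold.
\begin{itemize}
\item[\rm(a)] For every affine map $\ell(y)=u_0+A(y-x)$,
\begin{multline*}
\fint_{B_{\varrho/2}(x)}\varphi_{|A|}(|Du-A|)\dd y\le c\fint_{B_\varrho(x)}\varphi_{|A|}\Big(\frac{|u-\ell|}{\varrho}\Big)\dd y\\
+c\,\varphi(|A|)\Big[\omega\Big(\fint_{B_\varrho(x)}|u-u_0|+|u-\ell|\dd y\Big)^{\gamma}+\cV(\varrho)^\gamma\Big].
\end{multline*}
\item[\rm(b)] Let $a=a(x,\varrho)>0$ and $H(x,\varrho):=(\omega(\varrho a)^\gamma+\cV(\varrho)^\gamma)^\beta$. For each $\eps\in(0,1)$ there is $\delta_1>0$ such that $\Phi(x,\varrho)\le\delta_1\varphi(a)$ and $H(x,\varrho)\le\delta_1$ imply
\[
\Phi(x,\vartheta\varrho)\le c_{\rm dec}(\vartheta^2+\eps\vartheta^{-n})\big(\Phi(x,\varrho)+\varphi(a)H(x,\varrho)\big)\qquad\text{for all }\vartheta\in(0,1).
\]
The constant $c_{\rm dec}$ does not depend on $\eps$ or $\vartheta$.
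\item[\rm(c)] For each $\kappa\in(0,1)$ there are $\eps_\#,\tau,\varrho_\#\in(0,1)$ such that $\kappa\varphi(a(x,\varrho))\le\Phi(x,\varrho)\le\eps_\#$ and $\varrho\le\varrho_\#$ imply $\Phi(x,\tau\varrho)\le\Phi(x,\varrho)$.
\end{itemize}
The constants in {\rm(b)} and {\rm(c)} may depend on all the data of $f$ and $\varphi$, but not on the ball.
\end{proposition}

For an integer $m\ge2$, divide $Q=Q(x,r)$ into $m^n$ congruent cubes $Q_e=Q(x+re,r/m)$. Here $e$ runs through a finite subset of $(-1,1)^n$, and $\avg_e$ denotes the arithmetic mean over it.

\begin{lemma}\label{poinc}
Let $\psi=\varphi_a$ with $a\ge0$, and let $w\in W^{1,\varphi}(Q,\R^N)$ have mean zero. Then
\[
\fint_Q\psi\Big(\frac{|w|}r\Big)\dd y\le\frac cm\fint_Q\psi(|Dw|)\dd y+c\avg_e\psi\big(|(Dw)_{Q_e}|\big).
\]
\end{lemma}

\begin{proof}
Let $l=2r/m$ and $w_e=(w)_{Q_e}$. The mean of $w$ over a face of $Q_e$ differs from $w_e$ by at most $l\fint_{Q_e}|Dw|$. The means over the two faces orthogonal to the $i$-th axis differ by $l(\partial_iw)_{Q_e}$. So if $Q_e$ and $Q_{e'}$ belong to one row $\mathcal R$ of $m$ cubes parallel to an axis, then
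\[
\frac{|w_e-w_{e'}|}{2r}\le\frac1m\sum_{e''\in\mathcal R}|(Dw)_{Q_{e''}}|+\frac1m\Big(\fint_{Q_e}|Dw|\dd y+\fint_{Q_{e'}}|Dw|\dd y\Big).
\]
Join an arbitrary pair $e,e'$ by changing one coordinate at a time. If the pair is uniformly distributed, then so is each intermediate cube and each row used. We apply Jensen's inequality, the $\Delta_2$-condition and $\psi(t/m)\le\psi(t)/m$. This bounds $\avg_{e,e'}\psi(|w_e-w_{e'}|/r)$ by the right-hand side of the claim. Since $\avg_{e'}w_{e'}=0$, the same bound holds for $\avg_e\psi(|w_e|/r)$. Finally, Poincar\'e's inequality gives $\fint_{Q_e}\psi(|w-w_e|/r)\le\frac cm\fint_{Q_e}\psi(|Dw|)$.
\end{proof}

\section{The dimension of the singular set}

\subsection{A regularity criterion}

We first iterate Proposition~\ref{quoted}(b),(c) as in \cite{GSS}, but with a threshold that does not depend on the H\"older exponent.

\begin{lemma}\label{epsreg}
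There is $\eps_0>0$ with the following property. Let $\Omega_0$ be the set of $y\in\Omega$ for which some ball $B_\varrho(y)\Subset\Omega$ satisfies
\begin{equation}\label{small}
\varrho<\eps_0,\qquad\Phi(y,\varrho)<\eps_0\,(1+E(y,\varrho)),\qquad\Theta(y,\varrho)<\eps_0 .
\end{equation}
Then $\Omega_0$ is open, and $u\in C^{0,\alpha}_{\rm loc}(\Omega_0,\R^N)$ for every $\alpha\in(0,1)$.
\end{lemma}

\begin{proof}
We omit the centre $y$ and write $e=\Phi/\varphi(a)$. In this proof constants may depend on all the data.

\emph{The non-degenerate regime.} In Proposition~\ref{quoted}(b), fix $\vartheta\le1/4$ and then $\eps$ so that $c_{\rm dec}(\vartheta^2+\eps\vartheta^{-n})\le1/8$. Let $t=|(Du)_{\vartheta r}-(Du)_r|$ and $a=a(r)>0$. By \eqref{shift} and Jensen's inequality,
\[
c^{-1}\varphi(a)\min\{1,t/a\}^2\le\varphi_a(t)\le\vartheta^{-n}e(r)\varphi(a).
\]
Hence $t\le c_1\sqrt{e(r)}\,a$ when $e(r)$ is small. We can therefore fix $\kappa<\min\{1,\delta_1\}$ so small that $e(r)\le\kappa$ and $H(r)\le\kappa$ imply $\varphi(a(\vartheta r))\ge\frac12\varphi(a(r))$ and
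\begin{equation}\label{step}
a(\vartheta r)\le\big(1+c_1\sqrt{e(r)}\big)a(r)\le2a(r),\qquad e(\vartheta r)\le\tfrac14\big(e(r)+H(r)\big).
\end{equation}
Choose $\kappa'>0$ and $\varrho_1\le\varrho_0$ with $(\omega(\kappa')^\gamma+\cV(\varrho_1)^\gamma)^\beta\le\kappa$. Call a radius $r\le\varrho_1$ \emph{good} if $\Phi(r)\le\kappa\varphi(a(r))$ and $ra(r)\le\kappa'$. We claim that, for good $r$ and every $\sigma>0$,
\begin{equation}\label{good}
E(t)\le C_\sigma(r/t)^\sigma E(r)\qquad(0<t\le r),
\end{equation}
with $C_\sigma$ independent of $y$ and $r$.

If $a(r)=0$, then $Du=0$ on the ball. Otherwise \eqref{step} shows by induction that each $r_k=\vartheta^kr$ is good, with $r_ka(r_k)\le2^{-k}\kappa'$. Thus
\[
H(r_k)\le h_k:=\big(\omega(2^{-k}\kappa')^\gamma+\cV(\vartheta^k\varrho_1)^\gamma\big)^\beta\to0 .
\]
It follows that $e(r_k)\le e_k$, where $e_0=\kappa$ and $e_{k+1}=(e_k+h_k)/4$. The sequence $e_k$ tends to zero and does not depend on $y$ or $r$. So $a(r_k)/a(r)\le\prod_{i<k}(1+c_1\sqrt{e_i})$ grows subexponentially in $k$. Together with \eqref{basic}, this gives \eqref{good}.

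\emph{The degenerate regime.} Apply Proposition~\ref{quoted}(c) with this $\kappa$. By \eqref{basic}, the inequality $\Phi>\kappa\varphi(a)$ implies $E\le c_2\Phi$. Assume \eqref{small} with $\eps_0\le\min\{\kappa',\varrho_1,\varrho_\#\}$.

If $\Phi(\varrho)\le\kappa\varphi(a(\varrho))$, then $\varrho$ is good. If not, then $\Phi(\varrho)\le2\eps_0\le\eps_\#$, provided $\eps_0$ is small. We apply (c) at the radii $\tau^j\varrho$ for as long as $\Phi>\kappa\varphi(a)$. At these radii $\Phi\le\eps_\#$ and $E\le c_2$. If the process never stops, then $E(t)\le\tau^{-n}c_2$ for all $t\le\varrho$. If it stops at $r=\tau^j\varrho$, then this bound holds for $r\le t\le\varrho$. In that case $r$ is good as soon as $\eps_0\varphi^{-1}(\tau^{-n}c_2)\le\kappa'$.

In every case
\[
E(y,t)\le C_\sigma(\varrho/t)^\sigma(1+E(y,\varrho))\qquad(0<t\le\varrho,\ \sigma>0).
\]
For fixed $\varrho$, the conditions \eqref{small} are open in $y$. So $\Omega_0$ is open, and $\fint_{B_t(y)}|Du|\le C t^{-\sigma}$ locally uniformly in $\Omega_0$, for each $\sigma>0$. Morrey's growth theorem completes the proof.
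\end{proof}

\subsection{Decay of the integrated excess}

Write $J(x,r):=J(Q(x,r))$ and
\[
h(x,r):=\omega\Big(r\fint_{Q(x,r)}|Du|\dd y\Big)^\gamma+\cV(r)^\gamma .
\]

\begin{lemma}\label{decay}
There are an integer $m\ge2$ and $\delta\in(0,1]$, depending only on $n,N,\mu_1,\mu_2,\nu,L$, such that the following holds. Let $r\le\varrho_0$, and let $Z,Z'$ be open sets with $Q(x,r)\subset\Omega$ for $x\in Z$ and $Q(x,r)\subset Z$ for $x\in Z'$. Then
\[
\int_{Z'}J(x,r/m)\dd x\le m^{-\delta}\int_ZJ(x,r)\dd x+\int_Zh(x,r)\fint_{Q(x,r)}\varphi(|Du|)\dd y\dd x .
\]
\end{lemma}

\begin{proof}
Let $x\in Z$, $Q=Q(x,r)$ and $A=(Du)_Q$. Averaging \eqref{pyth} over the subcubes gives
\begin{equation}\label{split}
J(Q)=\avg_eJ(Q_e)+b,\qquad b:=\avg_e\cB((Du)_{Q_e},A).
\end{equation}
Let $\mathcal E$ be the set of $e$ with $Q_e\subset B_{r/2}(x)$. It does not depend on $x$ or $r$. For $m\ge m_0(n)$ it has at least $c_nm^n$ elements, with $c_n>0$.

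We apply Proposition~\ref{quoted}(a) on $B_r(x)$ with $\ell(y)=(u)_Q+A(y-x)$. The argument of $\omega$ is at most $cr\fint_Q|Du|$, by Poincar\'e's inequality, and $\omega(ct)\le c\,\omega(t)$ for $c\ge1$. Using \eqref{breg}, \eqref{pyth} and Lemma~\ref{poinc} for $w=u-\ell$, we find
\[
m^{-n}\sum_{e\in\mathcal E}J(Q_e)\le c\fint_{B_{r/2}(x)}\varphi_{|A|}(|Du-A|)\dd y\le c_*\Big(\frac{J(Q)}m+b+h(x,r)\fint_Q\varphi(|Du|)\dd y\Big).
\]
The constant $c_*$ does not depend on $m$. Eliminating $b$ by \eqref{split} yields
\[
\avg_eJ(x+re,r/m)+\frac1{c_*m^n}\sum_{e\in\mathcal E}J(x+re,r/m)\le\Big(1+\frac1m\Big)J(x,r)+h(x,r)\fint_Q\varphi(|Du|)\dd y .
\]
Now integrate over $x\in Z$. Since $Z'\subset Z+re$ for each $e$, the integral of the left-hand side is at least $(1+c_n/c_*)\int_{Z'}J(x,r/m)\dd x$. Fix $m\ge\max\{2,m_0\}$ with $m>c_*/c_n$. Then choose $\delta\in(0,1]$ with $(1+1/m)/(1+c_n/c_*)\le m^{-\delta}$.
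\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Let $\Omega_0$ be the set of Lemma~\ref{epsreg}. A point outside $\Sigma_1\cup\Sigma_2$ satisfies \eqref{small} for some $\varrho$, so $\Omega\setminus\Omega_0\subset\Sigma_1\cup\Sigma_2$.

For $\varrho\le1$, the inequality $\Theta(x,\varrho)\ge\eta$ implies $E(x,\varrho)\ge\varphi(\eta)/\varrho$. Hence
\[
\limsup_{\varrho\to0}\varrho^{1-n}\int_{B_\varrho(x)}\varphi(|Du|)\dd y>0\qquad\text{on }\Sigma_2 .
\]
As $\varphi(|Du|)$ is integrable, the standard density theorem gives $\mathcal H^{n-1}(\Sigma_2)=0$. It remains to prove $\dim_{\mathcal H}(\Sigma_1\setminus\Sigma_2)\le n-\delta'$ for each $\delta'\in(0,\delta)$.

Given $\eps,\eta>0$ and $0<\bar r\le\varrho_0$, let $S$ be the set of $x\in\Omega$ with $\dist(x,\partial\Omega)>2\bar r$ and
\[
\Phi(x,\varrho)\ge\eps(1+E(x,\varrho)),\qquad\Theta(x,\varrho)\le\eta\qquad\text{for all }\varrho\le\bar r .
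\]
We show that $\dim_{\mathcal H}S\le n-\delta'$ if $\eta$ and $\bar r$ are small, depending on $\eps$ and $\delta'$. This suffices, because countably many such sets cover $\Sigma_1\setminus\Sigma_2$. Put
\[
Z_R:=\{x:\dist(x,S)<R\},\qquad I(R):=\int_{Z_R}1+\varphi(|Du|)\dd x .
\]
Let $R=4\sqrt n\,r\le\bar r$, let $r_i=m^{-i}r$, and fix an integer $k\ge1$.

If $x\in Z_{3\sqrt nr}$, then $Q(x,r)\subset B_R(x_0)$ for some $x_0\in S$. For $i<k$, \eqref{basic} and Jensen's inequality give $r_i\fint_{Q(x,r_i)}|Du|\le cm^{kn}\Theta(x_0,R)$. Therefore
\[
h(x,r_i)\le h_*:=\omega(cm^{kn}\eta)^\gamma+\cV(\bar r)^\gamma .
\]
We apply Lemma~\ref{decay} at the radii $r_0,\dots,r_{k-1}$. We start from $Z_{3\sqrt nr}$ and reduce the width of the neighbourhood by $\sqrt n\,r_i$ at step $i$. Since $\sum r_i\le2r$, Fubini's theorem gives
\begin{equation}\label{upper}
\int_{Z_{\sqrt nr}}J(x,r_k)\dd x\le(m^{-k\delta}+kh_*)\,I(R).
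\end{equation}

Next let $t=r_k/5$ and $x\in Z_{2t}$. There is $x_0\in S$ with $B_t(x)\subset B_{3t}(x_0)\subset Q(x,r_k)$. By \eqref{Jmon} and the definition of $S$,
\[
J(x,r_k)\ge c^{-1}\Phi(x_0,3t)\ge c^{-1}\eps\fint_{B_t(x)}1+\varphi(|Du|)\dd y .
\]
Integrating over $Z_{2t}$ and using \eqref{upper}, we obtain
\[
I(\theta R)\le c\,\eps^{-1}(m^{-k\delta}+kh_*)\,I(R)\qquad\text{for all }R\le\bar r,\qquad\theta:=\frac{m^{-k}}{20\sqrt n}.
\]
Choose $k$ so that $2c\,\eps^{-1}m^{-k\delta}\le\theta^{\delta'}$. Then choose $\eta$ and $\bar r$ so that $kh_*\le m^{-k\delta}$. We get $I(\theta R)\le\theta^{\delta'}I(R)$, and hence $|Z_R|\le I(R)\le CR^{\delta'}$ for $R\le\bar r$. So $S$ has upper Minkowski dimension at most $n-\delta'$. \qed

\section{Minimizers with large singular sets}

This section does not use the previous two, and its notation is independent of theirs. Constants may depend on the whole construction.

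\subsection{Polyconvex integrands vanishing on a cone}

Let $M(P)$ be the vector of $2\times2$ minors of $P$. A \emph{null form} is a linear function of $M(P)$. If $\cN$ is a null form, then $\int\cN(Dv)\dd x$ depends only on the boundary values of $v\in W^{1,2}$.

We call $F$ \emph{$\eps$-polyconvex at $B$} if there are a matrix $\Xi$ and a null form $\cN$ such that
\[
F(P)\ge F(B)+\langle\Xi,P-B\rangle+\cN(P-B)+\eps|P-B|^2\qquad\text{for all }P .
\]
Suppose that this holds at every $B$, with the same $\eps>0$. Then $F-\eps|\cdot|^2$ is a supremum of polyaffine functions, so $F$ is strongly polyconvex. Moreover $\int F(B+D\eta)-F(B)\dd x\ge\eps\int|D\eta|^2\dd x$ for all test functions $\eta$.

The next result plays the role of the extension result in \cite[Section 3]{GT}, which treats compact manifolds. Step 3 of its proof is similar to the argument there.

\begin{proposition}\label{integrand}
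Let $\{0\}\neq K\subset\R^{N\times2}$ be a closed union of lines through the origin. Assume:
\begin{itemize}
\item[\rm(K1)] Some null form $\cN_*$ is positive on $K\setminus\{0\}$.
\item[\rm(K2)] If $P_1,\dots,P_l\in K$ and $\sum_iM(P_i)=M(A)$ for some $A\in\R^{N\times2}$, then all $P_i$ lie on one line through the origin.
\item[\rm(K3)] There is a positively $2$-homogeneous $F_0\ge0$, smooth away from $0$ and vanishing on $K$, with the following property. For each $A\in K\setminus\{0\}$ there is a null form $\cN_A$, invariant under translations along $\R A$, such that
\[
\cN_A(P)\ge\dist^2(P,\R A)\qquad\text{for all }P\in K\cup\ker D^2F_0(A).
\]
\end{itemize}
Then there are $\eps>0$ and a positively $2$-homogeneous $F\ge0$, smooth away from $0$, which vanishes exactly on $K$ and is $\eps$-polyconvex at every point.
\end{proposition}

\begin{proof}
Let $\cQ$ be the set of quadratic forms on $\R^{N\times2}$ that are negative on $K\setminus\{0\}$ and become positive definite when a suitable null form is added. It is an open convex cone. It contains $q_*:=\eps_*|\cdot|^2-\cN_*$ for small $\eps_*>0$.

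\emph{Step 1: for each $A\notin K$ there is $q\in\cQ$ with $q(A)>0$.} Let $\mathcal C$ be the convex cone generated by $M(K)$. It is closed, by (K1). There are three cases.

If $M(A)=0$, take $q=q_*$.

If $M(A)\notin\mathcal C$, then some null form $\cN$ satisfies $\cN\ge0$ on $K$ and $\cN(A)<0$. Take $q=-\cN+\delta q_*$ with small $\delta>0$.

If $M(A)\in\mathcal C\setminus\{0\}$, then (K2) gives $M(A)=M(A_0)$ for some $A_0\in K\setminus\{0\}$. Take
\[
q=\dist^2(\cdot,\R A_0)-\cN_{A_0}+\delta q_* .
\]
This form lies in $\cQ$ by (K3). Since $\cN_{A_0}(A)=\cN_{A_0}(A_0)=0$ and $A\notin\R A_0$, we have $q(A)>0$ for small $\delta>0$.

\emph{Step 2: a function that is strongly polyconvex off $K$.} On the space of quadratic forms, choose a smooth function $\chi\ge0$ that is positive exactly on the intersection of $\cQ$ with the open unit ball. Set
\[
F_1(P):=\int\max\{q(P),0\}\,\chi(q)\dd q,\qquad q_B:=\int_{\{q(B)>0\}}q\,\chi(q)\dd q .
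\]
The function $F_1$ is $2$-homogeneous and nonnegative. By Step 1 it vanishes exactly on $K$. It is smooth at each $P\ne0$: the functional $q\mapsto q(P)$ is nonzero, and can be made the first coordinate by a linear change of variables that locally depends smoothly on $P$.

We have $F_1\ge q_B$, with equality at $B$. For $B\in K$ we have $q_B=0$. For $B\notin K$, the form $q_B$ lies in $\cQ$ and depends continuously on $B$. Hence $F_1$ is $0$-polyconvex at every point. On each compact set disjoint from $K$ it is $\eps_1$-polyconvex, for some $\eps_1>0$.

\emph{Step 3: $F_2:=F_0+F_1$ is strongly polyconvex near $K$.} Fix $A\in K$ with $|A|=1$, and let $Y:=(K-A)\cup K\cup\ker D^2F_0(A)$. By (K3), $\cN_A\ge\dist^2(\cdot,\R A)$ on $Y$. Since $\cN_*(A)>0$, we also have $\cN_*(\xi)\ge c|\xi|^2-C\dist^2(\xi,\R A)$ for all $\xi$. So $\cN:=\cN_A+\delta\cN_*$ is positive on $Y\setminus\{0\}$ for small $\delta>0$.

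For $B$ near $A$, $|\xi|=1$ and $r>0$, put
\[
\Delta(B,\xi,r):=r^{-2}\big(F_2(B+r\xi)-F_2(B)-r\langle DF_2(B),\xi\rangle\big).
\]
This function extends continuously to $r\in[0,\infty]$. Its values at $r=0$ and $r=\infty$ are $\frac12D^2F_2(B)[\xi,\xi]$ and $F_2(\xi)$.

Since $F_2\ge0$ vanishes exactly on $K$, we have $\Delta(A,\xi,r)\ge0$. At a zero, a positive multiple of $\xi$ lies in $Y$, so $\cN(\xi)>0$. By compactness there are $\delta',\eps>0$ such that
\[
\Delta(B,\xi,r)+\delta'\cN(\xi)\ge\eps\qquad\text{for all $\xi$, all $r$ and all $B$ near $A$.}
\]
Thus $F_2$ is $\eps$-polyconvex at these $B$. By compactness again, one $\eps>0$ works on an open neighbourhood $O$ of $K\cap\{|P|=1\}$.

\emph{Step 4: conclusion.} Let $F:=F_2+\Gamma F_1$ with $\Gamma>0$. It is $\eps$-polyconvex at all points of $O$. The set $\{|B|=1\}\setminus O$ is compact and disjoint from $K$. Since $DF_2$ is globally Lipschitz, Step 2 shows that $F$ is $\eps$-polyconvex on this set if $\Gamma$ is large. By homogeneity the same holds at every $B\ne0$. Finally, $F+\delta\cN_*$ is positive on the unit sphere for small $\delta>0$. This covers $B=0$, after decreasing $\eps$.
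\end{proof}

\subsection{A self-similar map}

Fix $0<\lambda<1/2$ and $1\le\Lambda<1/(2\lambda)$. We identify $\R^2$ with $\mathbb C$, and write $[x]$ for the matrix of multiplication by $x$. Thus $\det[x]=|x|^2$.

\paragraph{The Cantor set.} Let $Q=(-1,1)^2$, let $z_0,\dots,z_3$ be the points $(\pm\frac12,\pm\frac12)$, and let $S_ix=z_i+\lambda x$. For a word $w=i_1\cdots i_j$ put $|w|=j$ and $S_w=S_{i_1}\circ\dots\circ S_{i_j}$. The empty word is allowed. The attractor $\Sigma_0$ of the $S_i$ has dimension $\log4/\log(1/\lambda)$.

Put $Q^\pm=(1\pm\eps)Q$, with $\eps>0$ so small that the squares $z_i+\Lambda\lambda\overline{Q^+}$ are disjoint and lie in $Q^-$. Define
\[
C:=\overline Q\setminus\bigcup_iS_iQ,\qquad U:=Q^+\setminus\bigcup_iS_i\overline{Q^-},\qquad R:=Q^+\setminus\overline{Q^-}.
\]
The set $U$ is open and connected. It contains the compact set $C$ and the five disjoint collars $R,S_0R,\dots,S_3R$. The sets $S_wC$ cover $Q\setminus\Sigma_0$. Two different sets $S_wU$ meet only if one word is obtained from the other by appending a letter, and $U\cap S_iU=S_iR$.

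To record a word by a number, let $\beta_i(b)=(b+2i)/8$. Set $b_\emptyset=0$ and $b_{wi}=\beta_i(b_w)$. All $b_w$ lie in the attractor $\mathfrak B\subset[0,1]$ of the $\beta_i$. Choose disjoint bounded open intervals $J_i\supset\beta_i([0,1])$, and let $J=\bigcup_iJ_i$.

\paragraph{Three auxiliary maps.} Take a vector field in $C_c^\infty(Q^-,\R^2)$ that equals $x-z_i$ on $z_i+\Lambda\lambda\overline{Q^+}$ for each $i$. Let $G_1$ and $G_2$ be its flow at the times $\log\Lambda$ and $\log(\Lambda/8)$. These are orientation preserving diffeomorphisms, equal to the identity outside a compact subset of $Q^-$. They satisfy the first two of the relations
\begin{equation}\label{slopes}
DG_1=\Lambda I,\qquad DG_2=\tfrac\Lambda8I,\qquad DG_3=\tfrac{i\Lambda}4I\qquad\text{on }S_iQ^+\quad(i=0,\dots,3).
\end{equation}
Choose $G_3\in C_c^\infty(Q^-,\R^2)$ satisfying the third.

\paragraph{A vector field.} Choose $\xi\in C_c^\infty(R)$ with $\xi\ge0$ and $\xi\not\equiv0$. Choose $\zeta\in C_c^\infty(U)$ with $\zeta\ge0$, $\zeta>0$ on $C$, and
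\[
\int\zeta\dd x=(1-4\lambda^2\Lambda^2)\int\xi\dd x .
\]
This is possible because $2\lambda\Lambda<1$. The right-hand side of the equation
\begin{equation}\label{flux}
\dv W=\zeta-\xi+\Lambda^2\sum_i\xi\circ S_i^{-1}
\end{equation}
then has integral zero. As $U$ is connected, there is a solution $W\in C_c^\infty(U,\R^2)$.

\paragraph{Four families of discs.} Let $s>0$ be less than half the distance from $C\cup\supp W$ to $\partial U$. Take the points of $s\mathbb Z^2$ within distance $s$ of $C\cup\supp W$. Sort them into four classes $k\in\{0,1\}^2$ according to the parity of their lattice coordinates. Let $D_k(r)$ be the union of the closed discs of radius $r$ about the points of class $k$. Put $r_1=\frac34s$, $r_2=\frac45s$ and $r_3=\frac9{10}s$.

The discs forming $D_k(r_3)$ are disjoint and lie in $U$. The interiors of the four sets $D_k(r_1)$ cover $C\cup\supp W$. Choose:
\begin{itemize}
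\item smooth functions $\chi_k$, supported in the interior of $D_k(r_1)$, with $\sum_k\chi_k=1$ on $\supp W$;
\item smooth functions $\eta_k$, supported in $D_k(r_3)$, with $\eta_k=1$ near $D_k(r_2)$;
\item smooth maps $T_k:\R^2\to\R^2$ with $\det DT_k\ge0$, $DT_k=0$ on $D_k(r_1)$, and $T_k=\id$ outside $D_k(r_2)$.
\end{itemize}
On the disc with centre $z$ one can take $T_k(x)=z+\tau(|x-z|)(x-z)$. Here $\tau$ is smooth and nondecreasing, $\tau=0$ on $[0,r_1]$ and $\tau=1$ on $[r_2,\infty)$. Define
\[
\Psi_k(x):=\Big(G_1(T_kx)-G_1(x),\ \chi_k(x)W(x),\ \eta_k(x)x,\ \tfrac12\eta_k(x)x^2\Big),
\]
where $x^2$ is the complex square. Then $\Psi_k\in C_c^\infty(U,\R^8)$. We extend it by zero.

\paragraph{The map.} For a map $\psi$ write $\psi_w:=(\Lambda\lambda)^{|w|}\psi\circ S_w^{-1}$. For the eight indices $\alpha=(p,k)$ with $p\in\mathbb Z/2$, set
\begin{gather*}
g:=\id+\sum_w(G_1-\id)_w,\qquad h:=\sum_w\big(b_w(G_2-\id)+G_3\big)_w,\\
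v_\alpha:=(g,0,0,0)+\sum_{|w|\equiv p}(\Psi_k)_w,\qquad v:=\big(h,(v_\alpha)_\alpha\big):Q^-\to\R^{66}.
\end{gather*}
In each series, the terms with $|w|=j$ have disjoint supports. Their sum is $O((\Lambda\lambda)^j)$ in $L^\infty$, and its gradient is $O((2\Lambda\lambda)^j)$ in $L^2$. So $v$ is continuous and belongs to $W^{1,2}$. It is smooth outside $\Sigma_0$, where the sums are locally finite.

\subsection{The cone of gradients}

We split $P\in\R^{66\times2}$ into $2\times2$ blocks according to the components of $v$. The block $\sH(P)$ corresponds to $h$. The blocks $\sE_\alpha(P),\sW_\alpha(P),\sX_\alpha(P),\sY_\alpha(P)$ correspond to the four planar components of $v_\alpha$.

For $p\in\mathbb Z/2$, $x\in U$ and $b\in J_i$, let $P_p(x,b)$ be the matrix with blocks
\begin{align*}
\sH&=b\,DG_2(x)+DG_3(x),\\
(\sE,\sW,\sX,\sY)_{(p,k)}&=(DG_1(x),0,0,0)+D\Psi_k(x),\\
(\sE,\sW,\sX,\sY)_{(p+1,k)}&=(DG_1(x),0,0,0)+\Lambda^{-1}D\Psi_k(S_ix)+\Lambda\sum_lD\Psi_k(S_l^{-1}x).
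\end{align*}
The map $P_p$ is smooth and bounded on $U\times J$. In the last line, the term with $S_ix$ vanishes unless $x\in R$, and the term with $S_l^{-1}x$ vanishes unless $x\in S_lR$. We have
\begin{align}
Dv(S_wx)&=\Lambda^{|w|}P_{|w|}(x,b_w)&&(x\in U,\ S_wx\in Q^-),\label{grad}\\
P_p(S_ix,b)&=\Lambda P_{p+1}(x,\beta_i(b))&&(x\in R,\ b\in\mathfrak B).\label{glue}
\end{align}

To see \eqref{grad}, let $|w|=j$. By \eqref{slopes} and induction on $j$, the partial sums of $g$ and $h$ over words shorter than $w$ have gradients $\Lambda^jI$ and $\Lambda^jb_wI$ on $S_wQ^+$. Longer words do not contribute to $g$ or $h$ on $S_wU$. In the series of the $\Psi_k$, only $w$, its predecessor and its four successors contribute. The last letter of a nonempty $w$ is the index $i$ with $b_w\in J_i$. Formula \eqref{glue} follows by comparing blocks, using \eqref{slopes} and the fact that $DG_1=DG_2=I$ and $DG_3=0$ on $R$.

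For $\alpha=(p,k)$, define
\begin{align*}
K&:=\{tP_p(x,b):\ t\in\R,\ p\in\mathbb Z/2,\ x\in U,\ b\in\mathfrak B\},\\
K_\alpha(r)&:=\{tP_p(x,b):\ t\in\R,\ x\in D_k(r),\ b\in\mathfrak B\}.
\end{align*}
If $x\in D_k(r_2)$ and $b\in J$, then the matrix $P=tP_p(x,b)$ satisfies
\begin{equation}\label{chart}
\det\sE_\alpha\ge0,\qquad\sX_\alpha=tI,\qquad\sY_\alpha=t[x],\qquad\sH=t\big(b\,DG_2(x)+DG_3(x)\big).
\end{equation}

\begin{lemma}\label{structure}
The set $K$ is closed and equals $\bigcup_\alpha K_\alpha(r_1)$. There is $c_*>0$ such that, for every $\alpha$,
\begin{itemize}
\item[\rm(a)] $\det\sE_\alpha\ge0$ on $K$, and $\det\sE_\alpha(P)\ge c_*|P|^2$ for $P\in K\setminus K_\alpha(r_2)$;
\item[\rm(b)] $\sE_\alpha=0$ on $K_\alpha(r_1)$, and $\sW_\alpha=0$ on $K\setminus K_\alpha(r_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Every $b\in\mathfrak B$ equals $\beta_i(b')$ for some $i$ and some $b'\in\mathfrak B$. So, by \eqref{glue}, a matrix $P_p(x,b)$ with $x$ in one of the five collars is a multiple of some $P_{p+1}(x',b')$.

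If $x\in U\setminus C$, then $x$ lies in a collar and the point $x'$ belongs to $C$. Hence $K$ is generated by the matrices $P_p(x,b)$ with $x\in C$ and $b\in\mathfrak B$. These form a compact set. It does not contain $0$, by \eqref{chart}, because the $D_k(r_1)$ cover $C$. This proves the first assertion.

Let $\alpha=(p,k)$ and $P\in K$. By the first paragraph, one of two cases occurs. In the first, $P=tP_p(x,b)$, so that
\[
\sE_\alpha=tD(G_1\circ T_k)(x),\qquad\sW_\alpha=tD(\chi_kW)(x).
\]
In the second, $P=tP_{p+1}(x,b)$ with $x$ outside the five collars, so that $\sE_\alpha=tDG_1(x)$ and $\sW_\alpha=0$. Now (a) and (b) follow from the properties of $T_k$ and $\chi_k$, since $\inf\det DG_1>0$ and $|P|\le C|t|$.
\end{proof}

\begin{lemma}\label{verify}
The cone $K$ satisfies {\rm(K1)--(K3)}.
\end{lemma}

\begin{proof}
Superscripts denote rows, and $y\wedge y':=y_1y_2'-y_2y_1'$ for $y,y'\in\R^2$.

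\emph{Proof of} (K1). Let
\[
\cN_*:=\sum_\alpha\big(\sW_\alpha^1\wedge\sX_\alpha^2+\sX_\alpha^1\wedge\sW_\alpha^2\big).
\]
Since $\eta_k=1$ near $\supp\chi_k$,
\[
\sum_k\Big(D(\chi_kW_1)\wedge D(\eta_kx_2)+D(\eta_kx_1)\wedge D(\chi_kW_2)\Big)=\dv W .
\]
The five collars are disjoint. So for $x\in C$ and $b\in\mathfrak B\cap J_i$ we obtain
\begin{align*}
\cN_*(P_p(x,b))&=\dv W(x)+\Lambda^{-2}(\dv W)(S_ix)+\Lambda^2\sum_l(\dv W)(S_l^{-1}x)\\
&=\zeta(x)+\Lambda^{-2}\zeta(S_ix)+\Lambda^2\sum_l\zeta(S_l^{-1}x)>0 .
\end{align*}
Indeed, on inserting \eqref{flux}, the nonzero terms containing $\xi$ are $\mp\xi(x)$ and $\pm\Lambda^2\xi(S_l^{-1}x)$, and they cancel in pairs.

\emph{Proof of} (K2). We may assume that all $P_i$ are nonzero. For any two fixed linear combinations $\ell,\ell'$ of rows, the hypothesis gives
\begin{equation}\label{minors}
\ell(A)\wedge\ell'(A)=\sum_i\ell(P_i)\wedge\ell'(P_i).
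\end{equation}
In particular $\cN_*(A)>0$. So $\sW_\alpha(A)$ has a nonzero row for some $\alpha=(p,k)$.

By Lemma~\ref{structure}(b), for each $i$ one of the blocks $\sW_\alpha(P_i)$ and $\sE_\alpha(P_i)$ vanishes. By \eqref{minors}, both rows of $\sE_\alpha(A)$ are then parallel to that nonzero row. Hence
\[
\sum_i\det\sE_\alpha(P_i)=\det\sE_\alpha(A)=0 .
\]
By Lemma~\ref{structure}(a), all $P_i$ lie in $K_\alpha(r_2)$. Write $P_i=t_iP_p(x_i,b_i)$ with $x_i\in D_k(r_2)$.

By \eqref{chart}, $\det\sX_\alpha(A)=\sum_it_i^2>0$. Let $\bar x$ and $\bar b$ be the means of the $x_i$ and the $b_i$ with weights $t_i^2$. Set $\mathsf Z:=\sY_\alpha-[\bar x]\sX_\alpha$, so that $\mathsf Z(P_i)=t_i[x_i-\bar x]$. Since $\sum_it_i^2[x_i-\bar x]=0$, formula \eqref{minors} shows that each row of $\mathsf Z(A)$ has zero wedge product with both rows of $\sX_\alpha(A)$. Those rows form a basis, so $\mathsf Z(A)=0$. Therefore
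\[
0=\det\mathsf Z(A)=\sum_it_i^2|x_i-\bar x|^2 ,
\]
and all $x_i$ equal $\bar x$.

We repeat the argument with $\mathsf Z':=\sH-(\bar b\,DG_2(\bar x)+DG_3(\bar x))\sX_\alpha$. Here $\mathsf Z'(P_i)=t_i(b_i-\bar b)DG_2(\bar x)$, and we obtain $\sum_it_i^2(b_i-\bar b)^2\det DG_2(\bar x)=0$. So all $b_i$ equal $\bar b$, and the $P_i$ are multiples of one matrix.

\emph{Proof of} (K3). For $\alpha=(p,k)$, let $O_\alpha$ be the open cone of matrices $P$ with $\det\sE_\alpha(P)<c_*|P|^2$ and
\[
t:=\sX_\alpha(P)_{11}\ne0,\qquad x:=\frac{\sY_\alpha(P)e_1}{t}\in U,\qquad b:=\frac{\langle t^{-1}\sH(P)-DG_3(x),DG_2(x)\rangle}{|DG_2(x)|^2}\in J .
\]
The map $\Pi_\alpha(P):=tP_p(x,b)$ is smooth and $1$-homogeneous on $O_\alpha$. By Lemma~\ref{structure} and \eqref{chart}, $O_\alpha$ contains $K_\alpha(r_1)\setminus\{0\}$. Also $K\cap O_\alpha\subset K_\alpha(r_2)$, so $\Pi_\alpha$ is the identity on $K\cap O_\alpha$.

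Choose smooth $0$-homogeneous functions $\theta_\alpha\ge0$ on $\R^{66\times2}\setminus\{0\}$, supported in $O_\alpha$ and equal to $1$ near $K_\alpha(r_1)\setminus\{0\}$. Put
\[
F_0(P):=\sum_\alpha\theta_\alpha(P)\,|P-\Pi_\alpha(P)|^2 .
\]
This function is nonnegative, positively $2$-homogeneous and smooth away from $0$, and it vanishes on $K$.

Let $A=t_0P_p(x_0,b_0)\in K_\alpha(r_1)\setminus\{0\}$, with $x_0\in D_k(r_1)$. Set $H_0:=b_0DG_2(x_0)+DG_3(x_0)$ and
\[
\cN_A:=c_1\det(\sH-H_0\sX_\alpha)+c_2\det(\sY_\alpha-[x_0]\sX_\alpha)+c_3\det\sE_\alpha .
\]
Each of the three matrices is obtained from $P$ by left multiplication and vanishes at $P=A$. So $\cN_A$ is a null form, invariant under translations along $\R A$.

Let $P=tP_p(x,b)$, with $x\in D_k(r_2)$ and $b$ in a fixed compact neighbourhood of $\mathfrak B$ in $J$. By \eqref{chart}, $\det\sE_\alpha(P)\ge0$ and
\begin{align*}
\det(\sH-H_0\sX_\alpha)(P)&=t^2\det\big((b-b_0)DG_2(x_0)+O(|x-x_0|)\big)\\
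&\ge t^2\big(c|b-b_0|^2-C|x-x_0|^2\big),\\
\det(\sY_\alpha-[x_0]\sX_\alpha)(P)&=t^2|x-x_0|^2 .
\end{align*}
On the other hand, $\dist^2(P,\R A)\le Ct^2(|x-x_0|^2+|b-b_0|^2)$. Taking first $c_1$ and then $c_2$ large, we get
\begin{equation}\label{NA}
\cN_A(P)\ge\dist^2(P,\R A)
\end{equation}
for all such $P$ and every $c_3\ge0$. By Lemma~\ref{structure}(a), \eqref{NA} also holds on $K\setminus K_\alpha(r_2)$ if $c_3$ is large.

Finally, let $\Xi\in\ker D^2F_0(A)$. Each term of $F_0$ is minimal at $A$, so
\[
0=D^2F_0(A)[\Xi,\Xi]\ge2|\Xi-D\Pi_\alpha(A)\Xi|^2 .
\]
Hence $\Pi_\alpha(A+\sigma\Xi)=A+\sigma\Xi+O(\sigma^2)$. For small $\sigma$, inequality \eqref{NA} applies to this matrix. Both sides of \eqref{NA} are quadratic forms that are invariant under translation by $A$. Dividing by $\sigma^2$ and letting $\sigma\to0$ gives \eqref{NA} for $\Xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

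Let $d_0=d-n+2\in(0,2)$, $\lambda=4^{-1/d_0}$ and $\Lambda=\lambda^{\alpha_0-1}$. Then $\lambda<1/2$, $\Lambda\ge1$ and $\dim_{\mathcal H}\Sigma_0=d_0$. The condition $\alpha_0>d_0/2$ means exactly that $2\lambda\Lambda<1$. Let $v$ and $K$ be as above, and let $F$ be given by Lemma~\ref{verify} and Proposition~\ref{integrand}.

\emph{The integrand.} For small $\delta>0$, the function $F+\delta\cN_*$ is positive on the unit sphere. After multiplication by a constant, we obtain a null form $\cN$ and a positively $2$-homogeneous function $\widehat F$ on $\R^{66\times2}$, smooth away from $0$, such that
\[
\widehat F\ge2|\cdot|^2,\qquad\widehat F\ge\cN,\qquad\widehat F=\cN\ \text{ on }K .
\]
Moreover $\widehat F$ is $\eps$-polyconvex at every point, for some $\eps>0$.

For $P\in\R^{N\times n}$, let $P'$ be the upper left $66\times2$ block and let $P''$ denote the remaining entries. Let $\psi\ge\max\{r,1\}$ be a smooth convex function with $\psi(r)=1$ for $r\le\frac12$ and $\psi(r)=r$ for $r\ge\frac32$. Define
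\[
f_1(P):=\widehat F(P')+\tfrac14|P''|^2,\qquad f_2(P):=1+|P|^2,\qquad f:=f_2\,\psi(f_1/f_2).
\]
We have $f=f_2$ wherever $\widehat F(P')\le f_2(P)/4$. Elsewhere $|P'|\ge c(1+|P|)$. So $f$ is smooth and satisfies \eqref{symbol}. Also $f\ge f_2$ everywhere, and $f=f_2$ near $0$. This gives (F1), (F2), (F6) and (F7) with $\varphi(t)=t^2$. Conditions (F4) and (F5) are trivial.

Fix a matrix $B$ and let $r=f_1(B)/f_2(B)\ge0$. By the convexity of $\psi$,
\[
f\ge a_1f_1+a_2f_2,\qquad a_1:=\psi'(r),\quad a_2:=\psi(r)-r\psi'(r),
\]
with equality at $B$. Both coefficients are nonnegative. If $r\ge\frac32$ then $a_1=1$, and otherwise $\frac32a_1+a_2\ge\psi(r)\ge1$. So $a_1+a_2\ge\frac23$. Both $f_1$ and $f_2$ are $\eps'$-polyconvex at $B$, with $\eps'=\min\{\eps,\frac14\}$. Hence $f$ is $\frac23\eps'$-polyconvex at every point. It is therefore strongly polyconvex and satisfies (F3).

\emph{The minimizer.} Let $\Omega$ be the cube in $\R^n$ centred at $0$ whose projection to the first two coordinates is $Q^-$. Set
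\[
u(x):=\big(\Gamma v(x_1,x_2),0\big)\in\R^N,\qquad\Sigma:=\{x\in\Omega:(x_1,x_2)\in\Sigma_0\}.
\]
Then $\dim_{\mathcal H}\Sigma=d$, and $u$ is smooth outside $\Sigma$. By \eqref{grad}, we have $Dv\in K$ and $|Dv|\ge c>0$ outside $\Sigma_0$. We choose $\Gamma$ so large that $|Du|^2\ge3$ almost everywhere. Then $f_1(Du)\ge\frac32f_2(Du)$, so
\[
f(Du)=f_1(Du)=\cN((Du)')\qquad\text{a.e. in }\Omega .
\]
On the other hand, $f(P)\ge f_1(P)\ge\cN(P')$ for every $P$. Thus, for all $\tilde u\in u+W^{1,2}_0(\Omega,\R^N)$,
\[
\int_\Omega f(D\tilde u)\dd x\ge\int_\Omega\cN((D\tilde u)')\dd x=\int_\Omega\cN((Du)')\dd x=\int_\Omega f(Du)\dd x .
\]

\emph{The singularities.} Fix one disc $D$ of some $D_k(r_2)$. Every neighbourhood of a point of $\Sigma_0$ contains sets $S_wD$ with $j=|w|$ even and arbitrarily large. By \eqref{grad} and \eqref{chart},
\[
\sX_{(0,k)}(Dv(S_wx))=\Lambda^jI,\qquad\sY_{(0,k)}(Dv(S_wx))=\Lambda^j[x]\qquad(x\in D).
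\]
By the first identity, the $C^{0,\alpha}$ seminorm of $v$ on $S_wD$ is at least
\[
c\,\Lambda^j\lambda^{j(1-\alpha)}=c\,\lambda^{j(\alpha_0-\alpha)}.
\]
This is unbounded in $j$ when $\alpha>\alpha_0$, which proves (i).

If $\alpha_0=1$, then $\Lambda=1$. So $Dv$ is bounded, by \eqref{grad}, and $u$ is Lipschitz. By the second identity, the oscillation of $Dv$ on $S_wD$ is bounded below independently of $w$. This proves (ii). \qed

\end{document}
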